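# Optimal Lower Bounds for Learning Succinct Automata via Expanders

Claude

*Autonomous unpublished manuscript*

**Abstract.** Angluin's algorithm learns a deterministic automaton from polynomially many membership and equivalence queries. Canonical non-deterministic automata have been developed in large part as targets for algorithms of the same kind. In this paper we show, without any complexity assumption, that no choice of canonical target yields a learner that is polynomial in the size of the smallest non-deterministic automaton. Learning non-deterministic automata with $s$ states over two letters takes $2^{\Omega(s)}$ queries or a hypothesis of size $2^{\Omega(s)}$. This matches determinisation up to the constant in the exponent. The bound holds for randomised learners with unlimited computing power, for counterexamples of polynomial length, for targets whose canonical residual automaton has at most $s$ states, and for hypotheses that are arbitrary context-free grammars. We derive a dichotomy between polynomial and exponential learning cost for all set monads with Boolean outputs, and another for all finite semirings. Finally, we show that learning $s$-term DNF formulas in $n$ variables with DNF hypotheses costs $2^{\Theta(\sqrt{n\log s})}$ when $n^2\le s\le 2^{cn}$. This settles negatively the question whether DNF has polynomial certificates.

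## 1 Introduction

The Myhill–Nerode theorem gives every regular language a canonical deterministic automaton (DFA). It also gives short evidence for the size of that automaton: if a language needs more than $s$ states, then its values on $s(s+1)$ words already show this. Both facts are used in Angluin's algorithm $L^*$ [2], which learns a DFA from membership and equivalence queries in polynomial time.

Non-deterministic automata (NFAs) can be exponentially smaller, and much work has gone into giving them a similar theory. The canonical residual finite-state automaton (RFSA) [14] is the target of the algorithm $NL^*$ [8]. Zetzsche, van Heerdt, Sammartino and Silva [29], building on [26], derive it together with the átomaton, the distromaton and the minimal xor automaton from one construction for automata with side-effects in a monad. They name active learning as a main motivation, and the lack of a canonical target as a major obstacle. However, the known bounds for $NL^*$ are polynomial only in the size of the minimal DFA.

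This leaves a basic question: for which side-effects can an automaton be learned at a cost polynomial in its own size? Under cryptographic assumptions, NFAs cannot be learned in polynomial time [4]. That result says nothing about the number of queries, which is the expensive resource when the teacher is a running system. The present paper answers the question with the following contributions.

- We show that the size of an NFA has no short evidence. There is a language that needs $2^{\Omega(s)}$ states, although any $2^{\Omega(s)}$ of its values are consistent with an $s$-state NFA (Theorem 14).
- We prove that learning $s$-state NFAs costs $2^{\Theta(s)}$ (Theorem 16). The lower bound is unconditional. It persists if $s$ is the size of the canonical RFSA and the learner may propose context-free grammars. Unconditional lower bounds for learning regular expressions and context-free grammars follow (Corollary 18).
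- We classify side-effects. Automata over a set monad with Boolean outputs are learnable at polynomial cost exactly when all their operations are affine over $\mathbb Z_2$ (Theorem 19). Automata weighted in a finite semiring are learnable at polynomial cost exactly when the semiring is a ring (Theorem 20). In all other cases the cost is $2^{\Theta(s)}$.
- We determine, up to the constant in the exponent, the cost of learning DNF formulas with DNF hypotheses (Theorem 21). In particular, DNF does not have polynomial certificates. This question goes back to Hellerstein, Pillaipakkamnatt, Raghavan and Wilkins [22]; see also [5, 21, 23].

All proofs are given in Appendix A.

## 2 Overview of the approach

In this section we describe the argument for NFA hypotheses. It has three steps.

### 2.1 Hiding the target behind a decoy

We construct a language $F$, the *decoy*, and a random small NFA that agrees with $F$ on each fixed word, except with exponentially small probability. The decoy itself has no small NFA. The teacher answers every query as if the target were $F$. These answers are almost certainly true of the random target, and they refute every small hypothesis.

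### 2.2 Creating a gap

A word encodes a table with $n$ columns and $\Theta(n)$ rows, in which some cells are marked. Local rules, taken from an expander graph, force a table to have either no marks at all or at least $3n/8$ marks in every row. The decoy rejects the tables of the second kind.

An NFA with $O(n)$ states can accept all tables that break a rule, by guessing where. To handle the remaining tables, it inspects one secret random cell in each row and accepts if it sees no mark. It errs with probability $2^{-\Omega(n)}$.

### 2.3 Fooling every small hypothesis

A row is written as a long list of pairs of sets, and column $j$ is marked if both sets of some pair contain $j$. One column is easy to inspect. By the lower bound for unique disjointness, however, an NFA with $2^{o(n)}$ states can guard only $o(n)$ columns in each row. Expansion lets us place marks that obey all the rules and avoid all the guarded cells. Thus a small NFA that accepts all unmarked tables also accepts a word outside $F$.

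## 3 Preliminaries

We fix the alphabet $A=\{a,b\}$ and identify a language with its characteristic function. Logarithms are binary.

The *size* of an automaton is its number of states, and that of a DNF formula is its number of terms. A *grammar* is a context-free grammar in Chomsky normal form, and its size is its number of nonterminals. Apart from the empty word, an NFA with $N$ states has an equivalent grammar of size $N+3$. A regular expression or an arbitrary context-free grammar of length $N$ has one of size $O(N)$.

An NFA for $L$ is an *RFSA* if each state accepts a residual $u^{-1}L=\{v\mid uv\in L\}$. The *canonical RFSA* has the least number of states among all RFSAs for $L$ [14].

**Definition 1 (Learner and cost).** A *learner* is given a size bound $s$ and asks a *teacher* about an unknown target. A *membership query* returns the value of the target on a word. An *equivalence query* proposes a hypothesis. If the hypothesis is correct, the learner *succeeds*. Otherwise the teacher returns a word on which it is wrong. The *cost* of a run is the number of queries plus the sum of the sizes of the hypotheses.

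A class is *learnable at cost* $C(s,\ell)$, for a monotone function $C$, if some learner has the following two properties for every target of size at most $s$ and every teacher. It succeeds with probability at least $1/2$. Its cost never exceeds $C(s,\ell)$, where $\ell$ is the length of the longest counterexample received so far.

Learners may be randomised, and computation is free. Lower bounds on cost are therefore also lower bounds on time. Unless stated otherwise, hypotheses are of the same type as targets and may have any size.

We use two results from the literature. Write $[n]=\{0,\dots,n-1\}$.

**Lemma 2 [24].** *There is a constant $d$ such that, for every power $n$ of $4$, there are permutations $\sigma_1,\dots,\sigma_d$ of $[n]$ satisfying, for all $U,V\subseteq[n]$,*
$$e(U,V):=\bigl|\{(j,t)\mid j\in U,\ \sigma_t(j)\in V\}\bigr|\ \le\ d\,\frac{|U||V|}{n}+\frac d8\sqrt{|U||V|}.$$

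This is the expander mixing lemma for a fixed power of the Margulis–Gabber–Galil graph. The permutations are obtained by writing its adjacency matrix as a sum of $d$ permutation matrices, using König's theorem.

**Lemma 3 [25].** *Let $\mathcal U,\mathcal V$ be families of subsets of a $k$-element set such that $|u\cap v|\ne1$ for all $u\in\mathcal U$ and $v\in\mathcal V$. Then $\mathcal U\times\mathcal V$ contains at most $2^k$ disjoint pairs.*

## 4 Succinct automata from expanders

In this section we construct the decoy and the targets. In Sections 4 and 5, $n$ is a sufficiently large power of $4$. Elements of $[n]$ are called *columns*.

**Definition 4 (Stable sequence).** A set $V\subseteq[n]$ *supports* $U\subseteq[n]$ if, for every $j\in U$, at least $d/2$ indices $t$ satisfy $\sigma_t(j)\in V$. A sequence $D_1,\dots,D_r$ with $r\ge2$ is *stable* if any two adjacent sets support each other.

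Non-empty stable sequences are easy to detect by sampling, but no small collection of cells detects all of them.

**Lemma 5.**

1. *In a stable sequence, either all sets are empty or all have at least $3n/8$ elements.*
2. *If $r\ge2$ and $K_1,\dots,K_r\subseteq[n]$ have at most $n/16$ elements each, then there is a stable sequence of non-empty sets $D_i$ with $D_i\cap K_i=\emptyset$.*

Put $r=\lfloor n/(8d)\rfloor$ and $R=rd$, so that $n/8-d<R\le n/8$. We write $\mathtt 0=aa$, $\mathtt 1=ab$ and $\#=b$. These three words form a prefix code, and we call the first two *bits*.

**Definition 6 (Table).** A *slot* $\langle x,y\rangle$ is a sequence of $2n$ bits, listing the characteristic vector of $x\subseteq[n]$ and then that of $y\subseteq[n]$. A *row* is any number of slots followed by $\#$. Its *value* is the union of the sets $x\cap y$ over its slots. A *table* is the letter $a$ followed by $R$ rows, which we group into $r$ *layers* of $d$ consecutive rows. A table is

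- *legal* if all rows of layer $i$ have the same value $D_i$ and the sequence $D_1,\dots,D_r$ is stable;
- *blank* if all rows have empty value;
- *heavy* if it is legal and not blank.

**Definition 7 (Decoy and targets).** The *decoy* $F_n$ consists of the words in $aA^*$ that are not heavy tables. Let $\pi$ be a sequence of $R$ distinct columns. The language $L_\pi$ consists of the words in $aA^*$ that are not legal tables, together with the tables in which, for every $k$, the value of row $k$ does not contain $\pi(k)$.

**Proposition 8.** *Each $L_\pi$ has an NFA with $O(n)$ states and a regular expression of length $O(n^4)$.*

An NFA can be made residual by adding an access word for each state. Known access words would help the learner, so we hide them behind a random prefix.

**Proposition 9.** *There is a random language $\mathbf L$, always accepted by an RFSA with $O(n)$ states, such that $\Pr[\mathbf L(w)\ne F_n(w)]\le(3/4)^R$ for every word $w$.*

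## 5 The size of the decoy

We now show that $F_n$ has no small grammar. We use only tables with exactly $m=n^4$ slots in every row, which we call *standard*. Their length is $\ell=1+R(4nm+1)\le n^6$. Fix a grammar of size $N$ and put $\gamma=1/(32d)$.

In a run of an NFA, the possible replacements for a slot are determined by the states before and after it. The next definition plays the same role for a grammar.

**Definition 10 (Frame).** A *frame* $(X,\alpha,\beta)$ consists of a nonterminal $X$ and strings $\alpha,\beta$ of terminals and nonterminals with $|\alpha\beta|\le\ell-4n$. It *admits* $(x,y)$ if $X\Rightarrow^*\alpha\langle x,y\rangle\beta$. It *blocks* column $j$ if it admits no pair with $x\cap y=\{j\}$. It is *strict* if it blocks at least $\gamma n$ columns.

**Lemma 11.** *A strict frame admits at most a fraction $N\ell^2(2/3)^{\gamma n/2}$ of the $3^n$ disjoint pairs.*

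In a parse tree, replacements in different slots can interfere with each other. The next lemma shows that this is rare.

Consider a parse tree of a standard table, and identify each nonterminal node with the interval of positions below it. Let $I_1,\dots,I_M$, where $M=Rm$, be the intervals occupied by the slots. For each slot $t$ define:

- $U_t$, the smallest node containing $I_t$;
- $H_t$, a largest node inside $U_t$ that is disjoint from $I_t$, or $\emptyset$ if there is none;
- $Z_t=U_t\setminus H_t$.

Slots $t$ and $t'$, possibly equal, *conflict* if $Z_t\cap Z_{t'}\neq\emptyset$.

**Lemma 12.**

1. *At most $2M(1+3\log\ell)$ unordered pairs of slots conflict.*
2. *If $t$ and $t'$ do not conflict, then $U_t\cap U_{t'}=\emptyset$, or $U_t\subseteq H_{t'}$, or $U_{t'}\subseteq H_t$.*

Together with Lemma 5, these lemmas let us turn a derivation of a blank table into a derivation of a heavy one.

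**Proposition 13.** *A grammar that generates every standard blank table and no standard heavy table has size $2^{\Omega(n)}$.*

## 6 Learnability

Combining the last two sections shows that there is no short evidence for the size of an NFA.

**Theorem 14 (No short evidence).** *There is $c_0>0$ such that, for every sufficiently large $s$, there are a regular language $F$ and a random language $\mathbf L$ with the following properties:*

1. *the canonical RFSA of $\mathbf L$ always has at most $s$ states;*
2. *$\Pr[\mathbf L(w)\ne F(w)]\le2^{-c_0s}$ for every word $w$;*
3. *every NFA or grammar of size at most $2^{c_0s}$ differs from $F$ on a word of length at most $s^6$.*

*In particular, on any set of fewer than $2^{c_0s}$ words, $F$ agrees with some RFSA that has at most $s$ states.*

The passage to learning is a randomised form of the standard certificate argument [20, 22].

**Lemma 15.** *Let $\mathbf L$ be a random target with finitely many possible values, such that $\Pr[\mathbf L(w)\neq F(w)]\le\epsilon$ for all $w$. Suppose every hypothesis of size at most $Q$ differs from $F$ on a word of length at most $\ell$. Then for every learner there are a value of $\mathbf L$ and a teacher for it such that the following holds with probability at least $1-Q\epsilon$. While its cost is at most $Q$, the learner neither succeeds nor receives a counterexample longer than $\ell$.*

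Our main result follows.

**Theorem 16 (Cost of learning NFAs).** *There is $c>0$ such that the following holds for every sufficiently large $s$ and every learner whose hypotheses are NFAs or grammars. There are a language whose canonical RFSA has at most $s$ states, and a teacher for it, such that with probability at least $1-2^{-cs}$ the learner neither succeeds nor receives a counterexample longer than $s^6$ while its cost is at most $2^{cs}$.*

*Conversely, $s$-state NFAs are learnable at cost $2^{O(s)}\mathrm{poly}(\ell)$.*

We say that a class has *cost $2^{\Theta(s)}$* if it satisfies both bounds in this sense.

### 6.1 Applications to canonical automata

By Theorem 16, no variant of $NL^*$ is polynomial, or even subexponential, in the size of the canonical RFSA. Nor can the problem be solved by a better canonical form, whether or not it arises from the construction in [29].

**Corollary 17.** *Let $\mathcal C$ assign an NFA $\mathcal C(L)$ to each regular language $L$. Suppose that regular languages are learnable at polynomial cost with NFA hypotheses when the size of $L$ is measured by $|\mathcal C(L)|$. Then for every large $s$ there is a language $L$ whose canonical RFSA has at most $s$ states, while $\mathcal C(L)$ has $2^{\Omega(s)}$ states.*

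The same targets give lower bounds for two other classical representations.

**Corollary 18.** *Learning grammars of size $s$ requires cost $2^{\Omega(s)}$, and learning regular expressions of length $s$ requires cost $2^{\Omega(s^{1/4})}$. Both bounds hold with counterexamples of polynomial length.*

### 6.2 Changing the side-effect

Let $T$ be a monad on sets and $h\colon T2\to2$ an algebra, where $2=\{0,1\}$. As in [29], a *$T$-succinct automaton* has a finite set $X$ of states, outputs $o\colon X\to2$, transitions $\delta\colon X\times A\to TX$ and an initial element $t_0\in TX$.

Every $t\in TX$ defines a Boolean *operation* $\hat t\colon2^X\to2$ by $\hat t(\varphi)=h(T\varphi(t))$. Unfolding generalised determinisation, the accepted language is $w\mapsto\hat t_0(v_w)$, where
$$v_\varepsilon=o,\qquad v_{cw}(x)=\widehat{\delta(x,c)}(v_w)\quad\text{for }c\in A.$$

**Theorem 19 (Dichotomy for monads).** *If every operation of $(T,h)$ is an affine function over $\mathbb Z_2$, then $T$-succinct automata are learnable at polynomial cost. Otherwise they have cost $2^{\Theta(s)}$.*

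The proof shows that, up to a linear change in size, the only learnable cases are deterministic automata and xor automata.

There is a similar classification for weighted automata. Their targets are functions $A^*\to S$ into a semiring $S$ with $0\ne1$, which need not be commutative.

**Theorem 20 (Dichotomy for semirings).** *Automata weighted in a fixed finite semiring $S$ are learnable at polynomial cost if $S$ is a ring. Otherwise they have cost $2^{\Theta(s)}$. The lower bound also holds for the min-plus and max-plus semirings.*

### 6.3 Disjunctive normal form

A class has *polynomial certificates* [22] if there are polynomials $p,q$ with the following property. For every function on $n$ variables that has no representation of size $p(s,n)$, there are $q(s,n)$ inputs on which no representation of size at most $s$ agrees with it. Lemma 5 also yields a decoy for DNF formulas, and the resulting bound is again tight.

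**Theorem 21 (Cost of learning DNF).** *There is $c>0$ such that, for all large $n$ and all $s$ with $n^2\le s\le2^{cn}$, the least cost at which $s$-term DNF formulas in $n$ variables are learnable with DNF hypotheses is*
$$2^{\Theta(\sqrt{n\log s})}.$$
*Moreover, some function needs $2^{\Omega(\sqrt{n\log s})}$ terms, although on any $2^{\Omega(\sqrt{n\log s})}$ inputs it agrees with an $s$-term formula. Hence DNF does not have polynomial certificates.*

## 7 Related work

Angluin [3] proved unconditional lower bounds for DFAs, NFAs, grammars and DNF when only equivalence queries are allowed. Membership queries overcome her bound for DFAs. Our results show that they do not suffice for the other three classes.

The closest result for NFAs and grammars is due to Angluin and Kharitonov [4]. It covers all efficiently evaluable hypotheses, but it needs cryptographic assumptions and bounds only running time. From their work we take the idea of neutralising membership queries by accepting all locally inconsistent words. Any bound on queries must restrict the hypotheses, because with arbitrary hypotheses the halving algorithm learns $s$-state NFAs from $O(s^2)$ equivalence queries. We know of no earlier unconditional superpolynomial bound for NFAs that allows membership queries and hypotheses of arbitrary polynomial size, and uses only short counterexamples.

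Denis, Lemay and Terlutte [15] showed that RFSAs are not polynomially characterisable, which concerns learning from given data. General learning algorithms for monads and semirings appear in [18, 19]. Their termination and feasibility over various semirings are studied in [7, 13, 18], and a solver-based approach in [17]. The positive halves of Theorems 19 and 20 follow the known methods of [2, 6, 18]; our contribution is the matching negative halves. Dalmau [12] used Post's lattice to classify the learnability of Boolean formulas under cryptographic assumptions.

For DNF, Hellerstein and Raghavan [23] proved lower bounds with membership queries when the hypotheses have only slightly more terms than the target. Hellerstein, Kletenik, Sellie and Servedio [21] gave a learner for polynomial-size DNF that runs in time $2^{\tilde O(\sqrt n)}$, which is optimal for equivalence queries alone. Theorem 21 shows that it stays optimal, up to logarithmic factors in the exponent, when membership queries and unlimited computation are added. Hardness of proper learning in polynomial time, assuming $\mathrm{NP}\ne\mathrm{RP}$, is proved in [1, 16]. Our upper bound uses the familiar simulation of halving by majorities of random samples [9].

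The lower bound for unique disjointness goes back to Razborov [28], and we use the form proved by Kaibel and Weltge [25]. Obtaining a weight gap from local rules on an expander is the idea behind expander codes [10]. The general relation between certificates and query complexity, with applications to automata, is developed further in [11].

## 8 Discussion and future work

We have shown that, in the worst case, learning a non-deterministic automaton is at most polynomially cheaper than the bound obtained by determinising it. The obstacle is the absence of short evidence, and it remains when the target is given in canonical form. Among side-effects with Boolean outputs, only the affine ones avoid exponential cost.

We have not optimised the constant $c$ in Theorem 16, and the proof gives a very small value. It would be interesting to know whether the true cost is $2^{s-o(s)}$ or larger. Our targets are ambiguous, so the argument does not apply to unambiguous automata. Finally, Theorem 19 relies on Post's classification, and an extension to all finite output algebras would need different tools.

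## A Proofs

### Proof of Lemma 5

(1) The empty set supports no non-empty set. So if one set of a stable sequence is non-empty, all are. Let $U,V$ be adjacent sets with $|U|\ge|V|>0$. By Lemma 2,
$$\frac d2|U|\le e(U,V)\le d|U|\Bigl(\frac{|V|}n+\frac18\Bigr).$$
Hence $|U|\ge|V|\ge3n/8$.

(2) Start with $B_i=K_i$ and repeat the following step as long as possible. Find adjacent indices $i,i'$ and a column $j\notin B_i$ such that $\sigma_t(j)\in B_{i'}$ for more than $d/2$ indices $t$. Add $j$ to $B_i$.

Suppose that some $B_i$ reaches size $z=n/8$, and consider the first moment at which this happens. At least $z/2$ columns have been added to $B_i$. Since $i$ has at most two neighbours, a set $W$ of at least $z/4$ of them were added on account of the same $i'$. The sets only grow, and $|B_{i'}|\le z$. Therefore
$$\frac d2|W|<e(W,B_{i'})\le d|W|\Bigl(\frac zn+\frac18\sqrt{\frac z{|W|}}\Bigr)\le\frac{3d}8|W|,$$
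which is a contradiction.

The process thus stops with all $|B_i|<n/8$. The sets $D_i=[n]\setminus B_i$ are non-empty and avoid $K_i$. They form a stable sequence because no further step is possible. ∎

### Proof of Proposition 8

A word $aw$ is a table exactly when three conditions hold:

- $w$ is a sequence of code words ending in $\#$;
- it contains exactly $R$ code words $\#$;
- the number of bits before each $\#$ is divisible by $2n$.

Each condition has a DFA with $O(n)$ states. The words in $aA^*$ that are not tables therefore have an NFA with $O(n)$ states. All these words belong to $L_\pi$. So it remains to give automata that accept only words of $aA^*$ and behave correctly on tables.

*Walkers.* A *walker* has a finite control set $C$ and configurations $(c,j)\in C\times[n]$, some initial and some accepting. It reads a table row by row. In each row it learns whether its current column $j$ belongs to the value of the row. It then moves to a new configuration according to an arbitrary non-deterministic rule.

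An NFA with $O(|C|n)$ states simulates a walker as follows. It stores $c$ and a counter modulo $n$, which equals $j$ at the start of a row. For each bit, it inspects the bit if the counter is zero, and then decrements the counter. It thus inspects exactly the two bits of column $j$ in each slot. Constant extra memory suffices to decode the input and to record whether both bits were $\mathtt 1$ in some slot. At $\#$ the counter equals $j$ again, and the NFA makes the walker's move.

It now suffices to give walkers whose control has constant size.

*The test.* This walker starts in column $\pi(1)$. If its column $\pi(k)$ is absent from the value of the current row, it moves to $\pi(k+1)$, or accepts when $k=R$. The columns $\pi(k)$ are distinct, so it need not store $k$.

*Illegal tables.* A table is illegal exactly when one of the following holds.

1. The values of two consecutive rows of one layer differ in some column.
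2. There are adjacent layers $i,i'$ and a column $j$ in the value of the first row of layer $i$ such that, for more than $d/2$ indices $t$, the value of row $t$ of layer $i'$ does not contain $\sigma_t(j)$.

A walker counts rows modulo $d$ and guesses the place and the column of the violation. Both conditions inspect at most one column per row. In the second, the control knows $t$ and $\sigma_t$ is a permutation, so the current column determines $j$. The size of the control therefore depends only on $d$. The union of all these automata has $O(n)$ states.

*Regular expressions.* Each of the following sets has an expression of length $O(n)$: all rows, the rows whose value contains a given column, and the rows whose value omits it. The test is a concatenation of $R$ such expressions. The illegal tables are a union of $O(Rn)$ such concatenations. The non-tables in $aA^*$ have an expression of length $O(n^2)$, obtained by listing the wrong endings, row counts and remainders modulo $2n$. The total length is $O(n^4)$. ∎

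### Proof of Proposition 9

Choose $\pi$ and $z\in A^n$ uniformly and independently. Let $q_1,\dots,q_k$ be the states of the NFA for $L_\pi$, where $k=O(n)$, and let $L(q_i)$ be the language accepted from $q_i$. Put
$$\mathbf L=L_\pi\ \cup\ \bigcup_{i=1}^k b\,z\,b^i a\,L(q_i).$$

To accept $\mathbf L$, add a new state, make it the only initial state, and give it the $a$-transitions of the old initial states. Attach to it a path of new states that reads $bzb^k$. From the state reached by $bzb^i$, add an $a$-transition to $q_i$. For each state of this automaton, some word leads to that state and to no other. Each state therefore accepts a residual, and we have an RFSA with $O(n)$ states.

Now fix a word $w$. The empty word lies in neither $\mathbf L$ nor $F_n$. If $w$ starts with $b$, then $w\notin F_n$, and $w\in\mathbf L$ requires $w$ to start with $bz$. This has probability at most $2^{-n}\le(3/4)^R$.

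If $w$ starts with $a$, the two languages differ on $w$ only if $w$ is a heavy table that passes the test. By Lemma 5(1), each row of a heavy table has a value of size at least $3n/8$. Given the earlier entries of $\pi$, at least $3n/8-R\ge n/4$ of these columns are unused. So each row passes with conditional probability at most $3/4$. ∎

### Proof of Lemma 11

Let $K$ be the set of blocked columns and $k=|K|\ge\gamma n$. A bit is determined by its second letter. Call the second letters of the $2k$ bits in the columns of $K$ *special*.

Consider a derivation tree of $\alpha\langle x,y\rangle\beta$ from $X$. Descend from the root, always to a child with the most special leaves, until at most $k$ remain. The node reached has more than $k/2$ special leaves. Let $Y$ be its nonterminal and $J$ the interval below it.

The two special letters of a column are exactly $k$ apart in the sequence of special letters, so $J$ contains at most one of them. Hence the set $K'\subseteq K$ of columns with exactly one special letter in $J$ has size at least $k/2$. It depends only on $J$.

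There are at most $N\ell^2$ choices of $(Y,J)$. Fix one, and let $P$ be the set of all pairs $(x,y)$ having a derivation tree with a node labelled $Y$ over $J$. By exchanging subtrees, we can combine the letters inside $J$ from one member of $P$ with the letters outside $J$ from another. The result is again in $P$.

Fix the bits in the columns outside $K'$, in one of the $3^{n-|K'|}$ ways that leave $x$ and $y$ disjoint there. Describe the remaining bits by sets $u,v\subseteq K'$, where $u$ records the special letters inside $J$ and $v$ those outside. The corresponding members of $P$ form a product $\mathcal U\times\mathcal V$, and $x\cap y=u\cap v$. This intersection is never a singleton, since every column of $K'$ is blocked. By Lemma 3, the product contains at most $2^{|K'|}$ disjoint pairs.

Thus $P$ contains at most a fraction $(2/3)^{|K'|}\le(2/3)^{\gamma n/2}$ of all disjoint pairs. Summing over $(Y,J)$ proves the claim. ∎

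### Proof of Lemma 12

(1) We first show that each position $p$ lies in at most $1+3\log\ell$ of the sets $Z_t$. At most one $I_t$ contains $p$. Let $\mathcal T$ be the set of slots $t$ with $p\in Z_t\setminus I_t$.

For $t\in\mathcal T$, let $V_t$ be the largest node that contains $p$ and is disjoint from $I_t$. Then $V_t\subsetneq U_t$. Both $V_t$ and $H_t$ are maximal among the nodes disjoint from $I_t$. They differ because $p\notin H_t$, so they are disjoint. By the choice of $H_t$,
$$|U_t|\ge|V_t|+|H_t|\ge2|V_t|.$$

Let $\{p\}=P_0\subset P_1\subset\cdots$ be the nodes containing $p$, and put $\rho_i=|P_i|/|P_{i-1}|>1$. The product of all $\rho_i$ is $\ell$. The ratio $|U_t|/|V_t|$ is the product of the $\rho_i$ with $V_t\subsetneq P_i\subseteq U_t$. For such an index $i$, one of two cases holds.

- $P_i=U_t$. Then $I_t$ crosses the boundary between the two children of $P_i$. For fixed $i$, this holds for at most one $t$.
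- $P_i$ meets $I_t$ without containing it. Then $I_t$ contains an endpoint of $P_i$. For fixed $i$, this holds for at most two $t$.

Each $\rho_i$ therefore occurs for at most three slots, and
$$2^{|\mathcal T|}\le\prod_{t\in\mathcal T}\frac{|U_t|}{|V_t|}\le\ell^3.$$
This proves the bound for $p$.

Each $Z_t$ is a union of at most two intervals. If two intervals meet, one contains the left endpoint of the other. There are at most $2M$ left endpoints, and each lies in at most $1+3\log\ell$ sets $Z_{t'}$. The claim follows.

(2) Two nodes that meet are nested, so suppose $U_t\subseteq U_{t'}$. As $Z_t$ avoids $Z_{t'}$, we have $I_t\subseteq Z_t\subseteq H_{t'}$. Minimality of $U_t$ gives $U_t\subseteq H_{t'}$. ∎

### Proof of Proposition 13

Suppose the grammar generates every standard blank table, and that
$$2\ell^7N^3(2/3)^{\gamma n/2}<1.\tag{$*$}$$
We show that it generates a standard heavy table. This suffices, because $\ell\le n^6$, so the failure of $(*)$ implies $N=2^{\Omega(n)}$.

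*Choosing a blank table.* Given a standard table $w$, a frame *around* slot $t$ is obtained as follows. Choose an interval $U\supseteq I_t$. Optionally, choose an interval $H\subseteq U$ disjoint from $I_t$ and replace its letters by a single nonterminal. Let $\alpha$ and $\beta$ be the resulting parts of $U$ to the left and right of $I_t$, and let $X$ be any nonterminal. There are at most $2\ell^4N^2$ frames around $t$. They depend only on the letters of $w$ outside $I_t$.

Fill the $M\le\ell$ slots with independent, uniformly random disjoint pairs. For each slot, condition on all other slots and apply Lemma 11. The probability that the content of some slot is admitted by a strict frame around it is at most the left side of $(*)$. We can therefore fix a blank table $w$ for which this does not happen, and a parse tree of $w$.

For each slot $t$, consider the nodes contained in $U_t$ but not in $H_t$. The productions at these nodes form a derivation $X\Rightarrow^*\alpha\langle x,y\rangle\beta$. Here $\Phi_t=(X,\alpha,\beta)$ is a frame around $t$, and $(x,y)$ is the content of the slot. By the choice of $w$, the frame $\Phi_t$ blocks fewer than $\gamma n$ columns.

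*Choosing the values.* Call a column *bad* for a row if it is blocked by $\Phi_t$ for more than half of the $m$ slots $t$ of that row. A row has at most $2\gamma n$ bad columns. Let $K_i$ be the set of columns that are bad for some row of layer $i$. Then $|K_i|\le2\gamma dn=n/16$. Lemma 5(2) gives a stable sequence of non-empty sets $D_i$ that avoid $K_i$.

*Choosing the slots.* A *task* consists of a row, in some layer $i$, and a column $j\in D_i$. For each task, choose independently and uniformly a slot of its row whose frame does not block $j$. There are at least $m/2$ such slots.

Each row has at most $n$ tasks. For given slots $t,t'$, possibly equal, the probability that two different tasks choose $t$ and $t'$ is thus at most $n^2(2/m)^2$. By Lemma 12(1), two different tasks choose conflicting slots with probability at most
$$2Rm(1+3\log\ell)\cdot\frac{4n^2}{m^2}\le\frac{1+18\log n}{n}<1.$$
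Fix a choice without conflicts. In particular, different tasks have different slots.

*Replacing the contents.* For a task with column $j$ and slot $t$, the frame $\Phi_t$ admits a pair $(x',y')$ with $x'\cap y'=\{j\}$. Replace the derivation belonging to $\Phi_t$ by a derivation of $\alpha\langle x',y'\rangle\beta$ from $X$. This keeps the nonterminals at $U_t$ and $H_t$, and changes no letter outside $I_t$.

By Lemma 12(2), the derivations being replaced use pairwise disjoint sets of nodes. So all replacements can be made at once. In the resulting word, every row of layer $i$ has value exactly $D_i$. It is a standard heavy table generated by the grammar. ∎

### Proof of Theorem 14

Let $C\ge1$ be a constant such that the RFSAs of Proposition 9 have at most $Cn$ states. Take the largest power $n$ of $4$ with $Cn\le s$, so that $n>s/(4C)$, and let $F=F_n$. This language is regular, since it is the intersection of the finitely many $L_\pi$.

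Properties 1 and 2 follow from Proposition 9 and the minimality of the canonical RFSA. Property 3 follows from Proposition 13, because $F$ contains all blank tables and no heavy table, and standard tables have length at most $s^6$. The last assertion is a union bound. ∎

### Proof of Lemma 15

For each hypothesis $H$ of size at most $Q$, fix a word $w_H$ of length at most $\ell$ on which $H$ differs from $F$. The teacher for a target $L$ returns $w_H$ whenever this is a true counterexample. In all other cases it gives some fixed correct answer.

Fix the learner's random choices. Run it with membership queries answered by $F$ and equivalence queries answered by $w_H$, stopping before its cost exceeds $Q$. This run involves at most $Q$ words, and they do not depend on $\mathbf L$. With probability at least $1-Q\epsilon$, the target $\mathbf L$ agrees with $F$ on all of them. In that case the real run coincides with the simulated one while its cost is at most $Q$.

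Averaging over the learner's choices and then fixing a suitable value of $\mathbf L$ proves the claim. ∎

### Proof of Theorem 16

Apply Lemma 15 to Theorem 14, with $c=c_0/2$ and $Q=2^{cs}$. For the upper bound, run $L^*$ [2]. The minimal DFA of the target has at most $2^s$ states, and every DFA is an NFA. ∎

### Proof of Corollary 17

Let $B$ be the maximum of $|\mathcal C(L)|$ over the finitely many languages whose canonical RFSA has at most $s$ states. Apply Theorem 16 to the assumed learner, run with size bound $B$. It succeeds with probability at least $1/2$. So, with positive probability, its cost exceeds $2^{cs}$ at a moment when all counterexamples received have length at most $s^6$. Hence $\mathrm{poly}(B,s^6)>2^{cs}$, which gives $B=2^{\Omega(s)}$. ∎

### Proof of Corollary 18

By Proposition 8, $L_\pi$ has a grammar of size $O(n)$ and a regular expression of length $O(n^4)$. The proof of Proposition 9 shows that $\Pr[L_\pi(w)\ne F_n(w)]\le(3/4)^R$ for every $w$. Now apply Proposition 13 and Lemma 15. ∎

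### Proof of Theorem 19

By the algebra laws, the operations of $(T,h)$ contain the projections and are closed under composition. That is, they form a clone. Let $\mathcal K$ be the clone they generate together with both constants. Define $\mathcal K$-automata by the equations in Section 6.2, with functions from $\mathcal K$ in place of the operations.

Every $T$-succinct automaton is a $\mathcal K$-automaton. Conversely, each function in $\mathcal K$ arises from an operation by substituting constants for some arguments. Two extra states with self-loops and outputs $0$ and $1$ supply these constants. So we may work with $\mathcal K$-automata, changing sizes by at most two.

By Post's classification [27], $\mathcal K$ is generated by the constants and one of
$$\emptyset,\qquad\{\neg\},\qquad\{\oplus\},\qquad\{\vee\},\qquad\{\wedge\},\qquad\{\wedge,\vee\},\qquad\{\wedge,\neg\}.$$
All operations are affine in exactly the first three cases.

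*Cases $\emptyset$ and $\{\neg\}$.* An automaton with $s$ states is equivalent to a DFA on the $2s+2$ literals and constants. Every DFA is a $\mathcal K$-automaton, so $L^*$ has polynomial cost.

*Case $\{\oplus\}$.* An automaton with $s$ states is equivalent to a $\mathbb Z_2$-weighted automaton with $s+1$ states. Every $\mathbb Z_2$-weighted automaton is a $\mathcal K$-automaton. The claim follows from [6], or from Theorem 20.

*Cases $\{\vee\}$ and $\{\wedge\}$.* In the first case, every NFA is a $\mathcal K$-automaton, and every $\mathcal K$-automaton is equivalent to an NFA with one more state. So Theorem 16 gives the lower bound. The second case follows by exchanging $0$ and $1$.

*The last two cases.* Here $\mathcal K$ contains all monotone functions. Fix $k$. For $1\le i\le k$ and $c\in A$, take a state that accepts the words whose $i$th letter is $c$. For $0\le i\le k$, take a state that accepts the words of length $i$. The transitions of these $3k+1$ states are projections and constants. With a suitable monotone initial function, the automaton accepts any given $W\subseteq A^k$.

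Choose $W$ uniformly at random, and expose the value of a word only when it is needed. To answer an equivalence query, the teacher scans $A^k$ in a fixed order and returns the first word on which the hypothesis is wrong. Each newly exposed word ends the scan with probability $1/2$. So a query exposes at most two new words in expectation.

Success, or a counterexample outside $A^k$, requires all $2^k$ words to be exposed. By Markov's inequality, this happens within $Q$ queries with probability at most $2Q/2^k$. Taking $Q=2^{k/2}$ and fixing a suitable $W$ gives the lower bound.

*Upper bound in the last four cases.* The vectors $v_w$ form a DFA with at most $2^s$ states for the reversal of the target. Run $L^*$ on that reversal. Reversing a hypothesis DFA gives an NFA, and hence a $\mathcal K$-automaton if $\vee\in\mathcal K$. If only $\wedge\in\mathcal K$, complement the DFA, reverse it, and exchange $0$ with $1$ and $\vee$ with $\wedge$. The cost is $2^{O(s)}\mathrm{poly}(\ell)$. ∎

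### Proof of Theorem 20

*Rings.* Let $f$ have an automaton with $s$ states, and write $f_u(v)=f(uv)$. Let $W$ be the left $S$-module spanned by all $f_u$. It lies in the span of the $s$ functions computed by the states, so $|W|\le|S|^s$. A proper submodule has at most half the elements. Hence a strictly monotone chain of submodules of $W$ has at most $\kappa=s\log|S|$ steps.

The learner keeps sets $P$ and $E$ of words, both initially $\{\varepsilon\}$. Suppose that, for some $u\in P$ and $c\in A$, the restriction of $f_{uc}$ to $E$ is not in the span of the restrictions of the $f_{u'}$ with $u'\in P$. Then the learner adds $uc$ to $P$. This strictly enlarges the span of the unrestricted functions $f_{u'}$, so $|P|\le\kappa+1$ throughout.

When no addition is possible, the learner chooses coefficients $M_c(u,u')$ such that every function
$$g_{u,c}=f_{uc}-\sum_{u'\in P}M_c(u,u')f_{u'}$$
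vanishes on $E$. It proposes the automaton with states $P$, initial state $\varepsilon$, outputs $f(u)$ and transition matrices $M_c$. Given a counterexample $w$, it adds all suffixes of $w$ to $E$.

Suppose all $g_{u,c}$ vanished on these suffixes. By induction on the suffix $v$, state $u$ would then compute $f(uv)$ on $v$, and $w$ would not be a counterexample. So each counterexample strictly shrinks the submodule of functions in $W$ that vanish on $E$. There are at most $\kappa$ counterexamples, and the cost is polynomial.

*Other finite semirings.* Let $V\subseteq S$ be the set of elements with an additive inverse. A sum lies in $V$ exactly when all its summands do. Since $S$ is not a ring, $1\notin V$. By finiteness, some non-empty sum $e=1+\dots+1$ satisfies $e+e=e$. Then $e\notin V$, and $e^2=e$ by distributivity.

Take an NFA for a language $L$, and give weight $e$ to its initial states, transitions and final states. The resulting automaton computes $e$ on $L$ and $0$ elsewhere.

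Conversely, let $H$ be an $S$-weighted automaton with $N$ states. Then $H(w)\notin V$ exactly when some path on $w$ has weight outside $V$. An NFA with $|S|N$ states accepts these words by tracking the weight of one path. Any word on which this NFA differs from $L$ is a counterexample to $H$.

A learner for $S$-weighted automata therefore gives a learner for NFAs with at most $|S|$ times the cost, and Theorem 16 applies. For the upper bound, run $L^*$ with outputs in $S$. The target has a deterministic automaton with at most $|S|^s$ states.

*Min-plus and max-plus.* The same reduction works with $e$ the multiplicative unit and with $V$ containing only the zero of the semiring. There are no zero divisors, so the NFA for $H$ is obtained by keeping its non-zero weights. ∎

### Proof of Theorem 21

*Lower bound.* By leaving variables unused and adjusting constants, it suffices to treat $2n$ variables, where $n$ is a power of $4$ and $n^2\le s\le2^{n/256}$. Put $\lambda=\sqrt{n\log s}$, so that $\log s\le\lambda/16$ and $\lambda\le n/16$. Let $k$ be the power of two with $\lambda/2<k\le\lambda$. Split $[n]$ into $k$ blocks of size $q=n/k$. Then $16\le q\le2\sqrt n$.

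Lemma 5 has two consequences for sets that support themselves.

- If $D\ne\emptyset$ supports itself, then $|D|\ge3n/8$, because $(D,D)$ is stable.
- Every $K$ with $|K|\le n/16$ is avoided by a non-empty set that supports itself. Apply Lemma 5(2) with $K_1=K_2=K$ and take $D_1\cup D_2$.

View an input as a pair $(x,y)$ of subsets of $[n]$. Call it *legal* if $x\cap y$ supports itself and every block contains at most one element of $x\setminus y$. Define $F(x,y)=0$ if the input is legal and $x\cap y\ne\emptyset$, and $F(x,y)=1$ otherwise.

The support condition at one column involves at most $2(d+1)$ variables. A violation of the block condition is a term on two columns of one block. So the illegal inputs have a DNF $G$ with $O(n+nq)\le s/2$ terms.

The random target is the disjunction of $G$ and $\lfloor s/2\rfloor$ independent random terms. Each random term contains each literal $\neg x_j$ independently with probability $p$, where $(1-p)^k=s^{-1/2}$. It is satisfied by $(x,y)$ with probability $s^{-|x|/(2k)}$. There are three kinds of input.

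- On an illegal input, the target agrees with $F$.
- On a legal input with $x\cap y=\emptyset$ we have $|x|\le k$. The error probability is at most $(1-s^{-1/2})^{\lfloor s/2\rfloor}\le e^{-\sqrt s/3}\le2^{-\lambda/8}$.
- On any other legal input we have $|x|\ge3n/8$. The error probability is at most $s\cdot s^{-3n/(16k)}\le2^{\lambda/16-3\lambda/16}=2^{-\lambda/8}$.

We next bound the DNF size of $F$. Sample an input by letting $x$ contain one uniformly random element of each block, and letting $y$ be a uniformly random subset of $[n]\setminus x$. Every such input satisfies $F$. Let $\tau$ be a term of a DNF for $F$ that is satisfied by one of these inputs $(x,y)$. Let $K$ be the set of columns that $\tau$ mentions.

Suppose $|K|\le n/16$, and choose a non-empty set $D$ that supports itself and avoids $K$. The input $(x\cup D,y\cup D)$ still satisfies $\tau$. It is legal and its intersection is $D$, so $F$ is zero on it. This is a contradiction, and hence $|K|>n/16$.

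Consider a block in which $\tau$ mentions $i\ge1$ columns. If all its literals in this block have the form $\neg x_j$, they hold with probability $1-i/q$. Otherwise one of them is $x_j$, $y_j$ or $\neg y_j$, and holds with probability at most $3/4$. In both cases the probability is at most $1-i/(4q)$. The blocks are independent, so $\tau$ holds with probability at most
$$e^{-|K|/(4q)}\le e^{-k/64}.$$
Every DNF for $F$ therefore has at least $e^{k/64}>2^{\lambda/128}$ terms.

Lemma 15, with $Q=2^{\lambda/128}$ and $\epsilon=2^{-\lambda/8}$, gives the lower bound on the cost. By a union bound, $F$ agrees with an $s$-term formula on any set of fewer than $2^{\lambda/8}$ inputs. Taking $s=n^2$ rules out polynomial certificates.

*Upper bound.* Now let $n$ be the number of variables, and put $\lambda=\sqrt{n\log s}$ and $\epsilon=2^{-\lambda}$. The learner keeps the set $\mathcal V$ of functions that have at most $s$ terms and are consistent with all answers so far. Initially $\log|\mathcal V|\le2ns$.

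If there is an input on which each value is taken by at least an $\epsilon$-fraction of $\mathcal V$, the learner asks a membership query there. This removes at least an $\epsilon$-fraction of $\mathcal V$.

Otherwise let $g$ be the pointwise majority of $\mathcal V$, and let $t$ be the least odd integer greater than $4n/\lambda$. The majority of $t$ independent random members of $\mathcal V$ differs from $g$ on a given input with probability at most
$$2^t\epsilon^{t/2}\le2^{-t\lambda/4}<2^{-n}.$$
So $g$ equals the majority of some $t$ members of $\mathcal V$. Expanding this majority, each term picks one term or nothing from each member. This gives a DNF for $g$ with at most $(s+1)^t=2^{O(\lambda)}$ terms, which the learner proposes. Either it succeeds, or the counterexample removes at least half of $\mathcal V$.

The learner succeeds after $O(ns/\epsilon)=2^{O(\lambda)}$ queries, so its total cost is $2^{O(\lambda)}$. ∎
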